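# Finite dimensional irreducible modules for finite W-algebras of classical type: all orbits and all central characters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brown and Goodwin classified the finite dimensional irreducible modules with integral central character for finite W-algebras of even multiplicity nilpotent elements. We give a combinatorial classification for every nilpotent element of $\mathfrak{so}_N$ or $\mathfrak{sp}_N$ and every central character. The modules over a primitive ideal correspond to orientations of the circles in a diagram computed by Robinson–Schensted insertion. For all nilpotent elements of standard Levi type we also extend the Brown–Goodwin highest weight classification to all central characters.

## 1. Introduction

Let $\tilde G$ be $\mathrm O_N(\mathbb C)$ with $N\ge3$, or $\mathrm{Sp}_N(\mathbb C)$. Let $G=\tilde G^\circ$ have Lie algebra $\mathfrak g$, rank $n$ and Weyl group $W$. Let $e\in\mathfrak g$ be nilpotent of Jordan type $\mathbf p$, and let $C\subseteq\tilde C$ be the component groups of its centralizers in $G$ and $\tilde G$. They act on the set $\operatorname{Irr}$ of finite dimensional irreducible modules of the finite W-algebra $U(\mathfrak g,e)$.

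**Previous results.** Brundan and Kleshchev [BK] settled type A. In the other classical types, Brown and Goodwin described $\operatorname{Irr}$ by tables in three cases:

- $e$ of even multiplicity, with integral central character [BG1, Theorem 5.13], see also [BG2];
- $e$ of even multiplicity, with any central character [BG3];
- $e$ of standard Levi type in types B and C, with integral central character [BG4].

The paper [BG4] leaves aside type D and defers non-integral central characters to later work. We know of no treatment of those cases.

For general $e$, Losev [Lo2] identified $\operatorname{Irr}/C$ with the set of primitive ideals of $U(\mathfrak g)$ with associated variety $\overline{Ge}$. Bai, Ma and Wang [BMW] compute associated varieties from highest weights. What remains is the $C$-orbit over each ideal. Losev and Ostrik [LO] computed it for integral central characters. For arbitrary central characters, Bezrukavnikov and Losev [BL] expressed its permutation module as a space of homomorphisms from a left cell module to a restricted Springer representation. To our knowledge that space has not been evaluated in general.

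**New results.**

- Theorem A evaluates it in closed form, directly from a highest weight, for all classical nilpotent orbits and all central characters.
- Theorem B gives the resulting parametrization of $\operatorname{Irr}$ as a $C$-set. It includes the distinguished and the non-special orbits.
- Theorem C extends the main theorem of [BG1] to all standard Levi elements in types B, C and D and all central characters. It includes an explicit component group action on highest weights, which the results of [LO, BL] do not provide.

**Credits.** Arc diagrams for left cells go back to Lusztig [Lu2] and are used in [LO]. Our rule for computing them is related to Garfinkle's open cycles [Ga, Mc]. Addition of symbols appears in [Lu3]. The reduction of Theorem C to three rows follows the strategy of Brown and Goodwin.

## 2. Statements

### 2.1 Nilpotent orbits

The cosets $0,\frac12\in\mathbb C/\mathbb Z$ are called *self-dual*, and the others *generic*. Fix a set $\mathcal R$ containing one coset from each generic pair $\{\zeta,-\zeta\}$. Put
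$$(d_0,d_{1/2})=(0,0),\ (0,1),\ (1,1)\quad\text{in types B, C, D},\qquad \kappa=d_0+d_{1/2}-1 .$$

Sequences are indexed by $i\ge1$ and added termwise. Partitions are padded with zeros. For self-dual $\zeta$ and a partition $q$, put
$$s^\zeta(q)_i=\left\lceil\frac{q_i+d_\zeta-i}2\right\rceil,\qquad v^\zeta=s^\zeta(\varnothing),\qquad v=v^0+v^{1/2}.$$
Call a box $(i,j)$ *counted* if $i+j+d_\zeta$ is odd. Then $s^\zeta(q)_i-v_i^\zeta$ is the number of counted boxes in row $i$ of $q$.

A part $p\ge0$ of $\mathbf p=(p_1\ge p_2\ge\cdots)$ is *good* if $p+\kappa$ is even. Its *block* is $I_p=\{i:p_i=p\}$. The remaining positions split into *bad pairs* $\{i,i+1\}$ with $p_i=p_{i+1}$. Define $u(\mathbf p)$ by
$$u_i=\frac{p_i+\kappa}2-i+1\ \text{ on blocks},\qquad u_i=u_{i+1}=\frac{p_i+\kappa+1}2-i\ \text{ on bad pairs}.$$
This sequence is weakly decreasing and determines $\mathbf p$. Its only repetitions are at the bad pairs.

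The group $\tilde C$ is an elementary abelian 2-group with a basis $c_p$ indexed by the distinct good parts $p>0$. Here $c_p$ is the class of a reflection in the orthogonal group of the multiplicity space of $p$. In type C we have $C=\tilde C$. In types B and D, $C$ consists of the products of an even number of the $c_p$.

### 2.2 The meander of a weight

For $\lambda\in\mathbb C^n$, in the usual coordinates, let $J(\lambda)$ be the annihilator of the simple module of highest weight $\lambda-\rho$. Every primitive ideal has this form.

The *double* of a sequence $(y_1,\dots,y_m)$ is $(y_1,\dots,y_m,-y_m,\dots,-y_1)$. The *shape* of a word is the shape of its Robinson–Schensted insertion tableau, with rows weakly increasing. Let $q^\zeta$ be the shape of the subword of the double of $\lambda$ formed by the entries in $\zeta$. Put
$$u(\lambda)=s^0(q^0)+s^{1/2}(q^{1/2})+\sum_{\zeta\in\mathcal R}q^\zeta.\tag{1}$$

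Let $\zeta$ be self-dual and $d=d_\zeta$. For $t\in\zeta$, let $q(t)$ be the shape of the subword of entries in $\zeta$ of absolute value at most $t$. The sequences $s(t)=s^\zeta(q(t))$ form the *path* of $\lambda$ in $\zeta$. It runs from $v^\zeta$ to $s^\zeta(q^\zeta)$.

The path determines a perfect matching $D^\zeta$ of the integers $\ge d$, whose pairs we call *arcs*.

1. Start with $s=v^\zeta$ and the arcs $\{d,d+1\},\{d+2,d+3\},\dots$.
2. Pass from each $s(t-1)$ to $s(t)$ in unit steps. Always raise the smallest term that has not reached its value in $s(t)$, taking the leftmost in case of a tie.
3. If raising $s_i$ makes it equal to $s_{i-1}$, replace the arcs $\{i-1,a\},\{i,b\}$ by $\{i-1,i\},\{a,b\}$. Do nothing if $\{i-1,i\}$ is already an arc.

Section 4 shows that this makes sense. The *meander* of $\lambda$ is the graph $D^0\cup D^{1/2}$. A *circle* is a connected component that does not contain $0$ and is not a pair $\{i,i+1\}$ with $u(\lambda)_i=u(\lambda)_{i+1}$. An *orientation* is a function $\omega$ from the circles to $\{\pm1\}$. In type D we require the product of its values to be $1$.

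**Theorem A.** Let $e$ and $\lambda\in\mathbb C^n$ be arbitrary.

1. The dense orbit in the associated variety of $J(\lambda)$ has Jordan type $\mathbf p$ if and only if $u(\lambda)=u(\mathbf p)$.
2. Suppose this orbit is $Ge$. Every circle $\Gamma$ is a union of blocks $I_p$ with $p>0$. Let $\phi_\Gamma$ be the character of $\tilde C$ with $\phi_\Gamma(c_p)=-1$ exactly when $I_p\subseteq\Gamma$. Then each module in $\operatorname{Irr}$ over $J(\lambda)$ has stabilizer
$$C\cap\bigcap_\Gamma\ker\phi_\Gamma$$
in $C$. These modules correspond to the orientations, with $(c\omega)(\Gamma)=\phi_\Gamma(c)\omega(\Gamma)$. If there are $h$ circles, the number of modules is $2^h$ in types B and C, and $2^{\max(h-1,0)}$ in type D.

Part 1 is a reformulation of [BMW]. The new assertion is part 2.

### 2.3 Tableaux

Write a bipartition $(\alpha,\beta)$ as $x=(\alpha_1,\beta_1,\alpha_2,\beta_2,\dots)$. A *bitableau* in a self-dual coset $\zeta$ is a pair of semistandard tableaux with nonnegative entries in $\zeta$. Its zeros must all lie in one component, which must be the first if $d_\zeta=0$. Its *path* consists of the decreasing rearrangements of $x(t)+v^\zeta$, where $x(t)$ is the shape of the entries $\le t$.

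A *$\mathbf p$-tableau* consists of a bitableau for each self-dual coset and a semistandard tableau with entries in $\zeta$ for each $\zeta\in\mathcal R$. Their shapes $x^\zeta$ must satisfy
$$x^0+v^0\text{ and }x^{1/2}+v^{1/2}\text{ are weakly decreasing},\qquad \sum_\zeta x^\zeta=u(\mathbf p)-v .$$
Its two paths define a meander, as above. The *content* of the central character of $J(\lambda)$ is the multiset of the $\lambda_i$, with signs changed so that each is an allowed entry.

**Theorem B.** Fix a central character. The primitive ideals with this central character and Jordan type $\mathbf p$ are in bijection with the $\mathbf p$-tableaux of its content, by a bijection preserving paths. Hence the modules in $\operatorname{Irr}$ with this central character form a $C$-set isomorphic to
$$\{(T,\omega):\ T\text{ such a tableau},\ \omega\text{ an orientation of its meander}\}.$$
If $\mathbf p$ is very even, this set parametrizes the modules for the two orbits together.

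Among tableaux with the same paths, the bijection is obtained by counting and is not claimed to be canonical.

**Example.** Take the distinguished orbit $\mathbf p=(5,3,1)$ in $\mathfrak{so}_9$ and the content $\{1,2,\frac12,\frac32\}$. Then $u(\mathbf p)-v=(2,2,0,\dots)$, which forces $x^0=x^{1/2}=(1,1,0,\dots)$. There are four tableaux, corresponding to the ideals $J(\pm1,2,\pm\frac12,\frac32)$. In either coset, the sign $+$ gives the arcs $\{1,2\},\{0,3\}$, and the sign $-$ gives $\{0,1\},\{2,3\}$.

| signs | circles | stabilizer in $C$ | modules |
|---|---|---|---|
| $+,+$ | $\{1,2\}$ | $\langle c_5c_3\rangle$ | 2 |
| $-,-$ | $\{2,3\}$ | $\langle c_3c_1\rangle$ | 2 |
| $+,-$ or $-,+$ | none | $C$ | 1 each |

So there are exactly six modules with this central character.

### 2.4 Highest weights

Now let $e$ be regular in the standard Levi subalgebra
$$\mathfrak g_0=\mathfrak{gl}_{l_1}\oplus\dots\oplus\mathfrak{gl}_{l_r}\oplus\mathfrak g'.$$
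Here $\mathfrak g'$ has the same type as $\mathfrak g$ and rank $K\ge0$, with $K\ne1$ in type D. The $l_i$ may be in any order. Up to $\tilde G$-conjugacy, this covers every element of standard Levi type.

A *table* $A$ has rows $A_1,\dots,A_r,Z,-A_r,\dots,-A_1$, listed from top to bottom. They are multisets of complex numbers, with $|A_i|=l_i$ and $Z=\{\pm z_1,\dots,\pm z_K\}$. The rows $A_i$ form the *upper half*. All rows other than $Z$ are *outer*.

Choose each $z_j$ to be nonpositive if its coset is self-dual, and in a coset from $\mathcal R$ otherwise. List $A_1,\dots,A_r,\{z_j\}$ in turn, each weakly increasing within every coset, to get $\lambda_A\in\mathbb C^n$. Let $L(A)$ be the corresponding irreducible highest weight module of [BGK].

In type D with $K>0$, changing the sign of the last coordinate may give a second module. It is the twist of $L(A)$ by the element $c_1\in\tilde C$, and we let $A$ stand for both. With this convention, tables label all irreducible highest weight modules.

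**Strict tables.** Let $A^\zeta$ be the subtable of entries in $\zeta$, and let $F^\zeta$ be the partition of its row lengths. A *chain* is a sequence of entries from distinct rows that strictly decreases from top to bottom. Put
$$\delta_j(A^\zeta)=\sum_i\min(j,F^\zeta_i)-(\text{largest size of a union of $j$ chains})\ \ge0 .$$
Call $A^\zeta$ *tight* if all $\delta_j$ vanish. By Greene's theorem [Gr], this means that its reading word has shape $F^\zeta$.

If $\zeta$ is self-dual and the middle row of $A^\zeta$ has length $2k$, call $j$ *exceptional* when $j$ is odd and
$$d_\zeta=0,\ j<2k\qquad\text{or}\qquad d_\zeta=1,\ j>2k>0 .$$
Call $A$ *strict* if the following hold.

- **(S1)** Every generic subtable is tight.
- **(S2)** For each outer row length $j$ of a self-dual subtable, $\delta_j=0$, except that $\delta_j=1$ is allowed for exceptional $j$.
- **(S3)** Formula (1), with each $q^\zeta$ replaced by $F^\zeta$, gives $u(\mathbf p)$.

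In (S2) we use the type D convention of [BG1]: a chain may contain both of the two central zeros of the reading word, if they lie in outer rows. Condition (S3) depends only on how many entries of each row lie in each coset.

**Operations on tables.** Given a tight array of rows and a permutation of its row lengths, exactly one array has the permuted lengths and the same insertion tableau. This follows from the RSK correspondence, since extremal weights have Kostka number one. We call it the *rearrangement*. It is computed by the row swaps of [BG1, §4.3].

The *standardization* $\hat y$ of a sequence $y$ in a self-dual coset is the signed permutation of $(1,\dots,m)$ whose double has the same relative order as the double of $y$. Equal entries count as increasing from left to right. We standardize a self-dual subtable through its *sequence*, the first half of its reading word.

A standardized subtable with three rows, of lengths $(l,2k,l)$, is encoded by the word $\tau=\tau_1\cdots\tau_{l+k}$, where $\tau_t\in\{1,2,3\}$ is the row containing $+t$.

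We use the usual crystal operators $f_1,f_2$ on such words. Match letters $i+1$ with later letters $i$ like brackets. Then $f_i$ changes the last unmatched $i$ to $i+1$, and $\varepsilon_i$ is the number of unmatched letters $i+1$. A word is *highest* if $\varepsilon_1=\varepsilon_2=0$.

Put $(i,i')=(2,1)$ if $l\ge2k$, and $(i,i')=(1,2)$ otherwise. Two words
$$f_i^{\,g}\eta\qquad\text{and}\qquad f_i^{\,g+1}f_{i'}\eta\qquad(\eta\text{ highest},\ g\ge0)\tag{2}$$
are *partners* if the shapes of their subtables have the same sequence $s^\zeta$.

For a three-row table $A$ satisfying (S1), define $A^*$ as follows.

- In each generic coset, take the rearrangement exchanging the top and bottom row lengths.
- In each self-dual coset, standardize, pass to the partner if there is one, and restore the original absolute values.

**Theorem C.** Let $e$ be of standard Levi type, and let $A$ be a table with arbitrary complex entries.

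1. Suppose $L(A)$ is finite dimensional and $p=l_i$ is good. Then $c_p$ acts on $A$ as follows. Rearrange the upper half in every coset so that row $i$ comes last, and mirror this in the lower half. Apply $*$ to the three middle rows. Then rearrange back. The remaining generators $c_p$ fix $A$.
2. $L(A)$ is finite dimensional if and only if $A$ is obtained from a strict table by a sequence of these operations.

The setting of [BG1] is $K=0$ in types C and D, with $\lambda_A$ integral and $l_1\le\dots\le l_r$. There no length is exceptional, and (S3) holds by substitution. So strict means justified row equivalent to column strict, by [BG1, Theorem 4.6], and Theorem C becomes the main theorem of [BG1]. The non-integral table given there as a counterexample, with top row $\{\pi,1\}$ in $\mathfrak{sp}_4$, is strict in our sense.

## 3. Results used

Let $W_m$ be the group of signed permutations. Let $[x]$ be its irreducible character labelled by the bipartition $x$, with $[(m,0,0,\dots)]$ trivial. Put $b(x)=\sum_i(i-1)x_i$. Left cell modules are normalized so that the cell of the identity affords the trivial character.

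**(Q1) Primitive ideals** (Duflo, Joseph, Vogan, Lusztig; see [Ja], [BL, §2], [BMW]). Let $W_{[\lambda]}$ be the integral Weyl group, and let $w(\lambda)$ be its shortest element with $w(\lambda)^{-1}\lambda$ antidominant.

- Every primitive ideal with the central character of $J(\lambda)$ is $J(\lambda')$ for some $\lambda'\in W_{[\lambda]}\lambda$. The elements $w(\lambda')$ form a union of left cells. Two of them give the same ideal exactly when they lie in the same left cell.
- Reflection in a non-integral simple root does not change $J(\lambda)$.
- The associated variety of $J(\lambda)$ has codimension $2a(w(\lambda))$ in the nilpotent cone, where $a$ is Lusztig's function.
- In type A, left cells correspond to insertion tableaux. A tableau of shape $\mu$ gives the irreducible character $\mu$, and $a=b(\mu)$. The Jordan type of $J(\lambda)$ is the sum of the shapes over all cosets.

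**(Q2) Induction of cells** [BV2, Ge]. Let $W'$ be a standard parabolic subgroup of a Weyl group, and let $X$ be the set of shortest representatives of the cosets $wW'$. If $\sigma$ is a left cell of $W'$, then $X\sigma$ is a union of left cells affording the module induced from that of $\sigma$.

Fix a self-dual coset $\zeta$ and write $d=d_\zeta$. Its factor of the integral Weyl group is $W_m^d$, where $W_m^0=W_m$ and $W_m^1$ is the subgroup of type $D_m$, trivial for $m\le1$. For a sequence $y$ in $\zeta$, or a signed permutation, define $w(y)\in W_m^d$ as in (Q1). Let $\chi(y)$ be the character of its left cell, induced to $W_m$. Let $s(y)=s^\zeta(q)$, where $q$ is the shape of the double of $y$.

The element $w(y)$ is determined by the set of positive roots that are positive on $y$. Hence $w(\hat y)=w(y)$. If $d=1$, changing the sign of the entry $\pm1$ of $\hat y$ does not change this element either.

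Let $\theta$ change the sign of the last coordinate. If $d=1$, then $w(\theta y)=\theta w(y)\theta$, so $\chi(\theta y)=\chi(y)$.

**(Q3) Classical cells** ([BV1, Theorem 18], see also [BMW]; and [Lu2]). For each constituent $[x]$ of $\chi(y)$, the sequence $x+v^\zeta$ is a rearrangement of $s(y)$. We have $a(w(y))=b(s(y)-v^\zeta)$. The character $\chi(y)$ is multiplicity free with $2^{\lfloor z/2\rfloor}$ constituents, where $z$ is the number of values occurring exactly once in $s(y)$.

The *standard colouring* makes odd positions black and even positions, including $0$, white. A *colouring* $\epsilon$ is obtained from it by reversing the colours on a finite set of positive positions that is *balanced*, meaning that it has equally many odd and even elements. Let $s^\epsilon$ be the rearrangement of $s$ that puts the black terms, in order, in the odd places, and the white terms, in order, in the even places.

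**(Q4) Springer correspondence** ([Lu1, §§11–13], [Ca, §13.3]). Let $u=u(\mathbf p)$. The Springer fibre $\mathcal B_e$ has dimension $b(u-v)$, half the codimension of $Ge$ in the nilpotent cone. As a $W\times C$-module,
$$H_{\rm top}(\mathcal B_e)=\bigoplus_S\,[u^{\epsilon_S}-v]\otimes\phi_S .$$
Here $S$ runs over the finite balanced unions of blocks, $\epsilon_S$ reverses the colours on $S$, and $\phi_S(c_p)=-1$ exactly when $I_p\subseteq S$. In type D we restrict to $W$ and take one $S$ from each complementary pair. If $\mathbf p$ is very even, then $C=1$ and we take one of the two constituents of $[u-v]|_W$.

**(Q5) Fibres** ([Lo2, Theorem 1.2.2], [BL, §5]). The modules in $\operatorname{Irr}$ over a primitive ideal $J(\lambda)$ with associated variety $\overline{Ge}$ form one orbit $C/H$. If $[\sigma]$ is the left cell module of $w(\lambda)$, then
$$\mathbb C[C/H]\cong\operatorname{Hom}_{W_{[\lambda]}}\big([\sigma],H_{\rm top}(\mathcal B_e)\big)$$
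as $C$-modules. This holds for regular and singular central characters.

**(Q6) Highest weights** ([Lo1, Lo3]; see [BG4, §2.3]). The ideal of $U(\mathfrak g)$ attached to $L(A)$ is $J(\lambda_A)$. Its associated variety contains $\overline{Ge}$, with equality exactly when $L(A)$ is finite dimensional. Together with (Q5), this shows that a table with $L(A)$ finite dimensional is $\tilde C$-conjugate to $A'$ exactly when $J(\lambda_A)$ and $J(\lambda_{A'})$ are $\tilde G$-conjugate.

**(Q7) Levi subalgebras** [BG1, Proposition 3.6 and §3.6]. Let $\mathfrak l\supseteq\mathfrak g_0$ be a standard Levi subalgebra, and suppose $L(A)$ is finite dimensional. Then so is the irreducible $U(\mathfrak l,e)$-module with highest weight $A$, and $L(A)$ is the simple head of the module parabolically induced from it. This correspondence commutes with twisting by elements of $\tilde G$ that centralize $e$ and the centre of $\mathfrak l$.

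We also use standard facts on RSK and crystals [Fu, BS], and the Littlewood–Richardson rules for $W_m$ [GP, §6.1].

## 4. The character of a left cell

Fix a self-dual coset $\zeta$. Consider pairs $(s,D)$ with the following properties:

- $s$ is the decreasing rearrangement of $x+v^\zeta$ for some bipartition $x$, so no value occurs three times;
- $D$ is a perfect matching of the integers $\ge d$ whose arcs join positions of opposite parity;
- equal terms of $s$ are joined by an arc.

The starting pair in §2.2 has these properties. Call a colouring *proper* for $D$ if the ends of each arc have different colours, and put
$$\mathcal X(s,D)=\{s^\epsilon-v^\zeta:\epsilon\text{ proper for }D\}.$$

Proper colourings arise from the standard one by reversing finitely many arcs not containing $0$. Reversing an arc changes $s^\epsilon$ exactly when its terms are unequal. So $\mathcal X(s,D)$ consists of $2^{\lfloor z/2\rfloor}$ bipartitions, with $z$ as in (Q3), and it contains $s-v^\zeta$.

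**Lemma 1.** Let $x\in\mathcal X(s,D)$, and let the bipartition $x^+$ be obtained by adding one box. The decreasing rearrangement $s^+$ of $x^++v^\zeta$ arises by raising one term $s_i$, the leftmost with its value. Let $D^+$ be given by rule 3 of §2.2. Then $(s^+,D^+)$ has the properties above, and $x^+\in\mathcal X(s^+,D^+)$.

*Proof.* The only new equality can be $s^+_{i-1}=s^+_i$. Rule 3 joins these positions, preserves the parity condition, and does not disturb the other equal pairs of $s^+$.

Write $x+v^\zeta=s^\epsilon$ with $\epsilon$ proper. After reversing an arc with equal terms if necessary, the raised term is the one in position $i$. Then $x^++v^\zeta=(s^+)^\epsilon$.

If $s^+_{i-1}=s^+_i$, these two positions have different colours, because the odd and even subsequences of $x^++v^\zeta$ strictly decrease. The other ends of their arcs then also have different colours. So $\epsilon$ is proper for $D^+$. ∎

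In a bitableau, the boxes with a given entry form a horizontal strip in each component. They can therefore be added in increasing order of the term of $x+v^\zeta$ that they raise. This is the order prescribed by rule 2. So the rules make sense for the path $\gamma$ of any bitableau. Let $(s,D)$ be the final pair, and write $\mathcal X(\gamma)=\mathcal X(s,D)$. By Lemma 1,
$$\text{every bitableau with path }\gamma\text{ has its shape in }\mathcal X(\gamma).\tag{3}$$

**Proposition 2.** Fix a $W^d_m$-orbit of sequences in $\zeta$. Consider bitableaux whose entries are the absolute values occurring in this orbit. The path $\gamma$ of any $y$ in the orbit is the path of such a bitableau, and
$$\chi(y)=\sum_{x\in\mathcal X(\gamma)}[x].$$
For any path $\gamma$ ending at $s$, the elements $w(y)$ with path $\gamma$ form a union of left cells. The number of these cells equals the number of bitableaux with path $\gamma$ and shape $s-v^\zeta$.

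*Proof.* If $d=1$, then $s(\theta y)=s(y)$ by (Q3). Applying this to subsequences shows that $y$ and $\theta y$ have the same path. So we may assume that the antidominant element $y_0$ of the orbit has no positive entry.

We show by induction on $m$ that the $w(y)$ with path $\gamma$ form a union of left cells, whose characters induced to $W_m$ have sum
$$\sum_{T\text{ with path }\gamma}[\operatorname{shape}T].\tag{4}$$

The case $m=0$ is trivial. If $m>0$ and $y_0=0$, the only element is the identity. Its induced character is $[(m,0,\dots)]$ for $d=0$, and $[(m,0,\dots)]+[(0,m,0,\dots)]$ for $d=1$. This agrees with (4).

Otherwise, let $t>0$ be the largest absolute value, and let $m'$ entries have smaller absolute value. The parabolic subgroup $W'=S_{m-m'}\times W^d_{m'}$ contains the stabilizer of $y_0$. So the elements $w(y)$ are exactly the products $w_1\cdot(1,w(y'))$, with $w_1\in X$ and $y'$ in the orbit of the last $m'$ entries of $y_0$.

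The element $w_1$ keeps the positive roots of $W'$ positive. Hence deleting the entries $\pm t$ from $y$ leaves $y'$, or possibly $\theta y'$ if $d=1$. So the path of $y$ below $t$ is the path of $y'$.

By (Q2) and induction, the elements with a prescribed path below $t$ form a union of left cells. By Pieri's rule, their total character is obtained from (4) by adding a horizontal strip to each component in all ways, with $m-m'$ boxes in total. By (Q3), prescribing the final sequence $s$ selects whole cells. It selects exactly the constituents for which $x+v^\zeta$ is a rearrangement of $s$. This proves (4).

By (3) and (4), every constituent of $\chi(y)$ belongs to $\mathcal X(\gamma)$. By (Q3), $\chi(y)$ is multiplicity free with $|\mathcal X(\gamma)|$ constituents. This gives the formula for $\chi(y)$. Comparing the multiplicities of $[s-v^\zeta]$ in (4) counts the cells. ∎

## 5. Proofs of Theorems A and B

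In the next lemma, sequences are truncated to $2R$ terms, for any sufficiently large $R$. For weakly decreasing $s$, let $P(s)$ be the convex hull of its rearrangements. A vector lies in $P(s)$ exactly when, for every $j$, any $j$ of its coordinates have sum at most $s_1+\dots+s_j$, with equality for $j=2R$. In particular $P(s)+P(s')\subseteq P(s+s')$.

**Lemma 3.** For $\zeta=0,\frac12$, let $x^\zeta$ be a bipartition, and let $s^\zeta$ be the decreasing rearrangement of $x^\zeta+v^\zeta$. Let $\mu^1,\dots,\mu^k$ be partitions, and put $u=s^0+s^{1/2}+\sum\mu^j$. Let $\Xi$ be the character of $W_n$ induced from
$$[x^0]\boxtimes[x^{1/2}]\boxtimes\mu^1\boxtimes\dots\boxtimes\mu^k\quad\text{on}\quad W_{|x^0|}\times W_{|x^{1/2}|}\times\prod_j S_{|\mu^j|},$$
where $n$ is the total size.

1. If $[x]$ occurs in $\Xi$, then $x+v\in P(u)$.
2. The constituents for which $x+v$ is a rearrangement of $u$ are exactly the $[\pi u-v]$, where $\pi$ is a permutation with $\pi s^\zeta=x^\zeta+v^\zeta$ for both $\zeta$.

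*Proof.* Embed $\mathrm{GL}_R\times\mathrm{GL}_R$ in $\mathrm{GL}_{2R}$ on the odd and the even coordinates. A bipartition $x$ is a dominant weight of this subgroup, with irreducible module $V(x)$. By the Littlewood–Richardson rules, the multiplicity of $[x]$ in $\Xi$ is that of $V(x)$ in
$$M=V(x^0)\otimes V(x^{1/2})\otimes\bigotimes_jV_{\mathrm{GL}_{2R}}(\mu^j).$$

The weights $v^0,v^{1/2},v$ are strictly dominant for the subgroup. If $v'$ is strictly dominant and $\xi\neq x$ is a weight of $V(x)$, then $\|\xi\|\le\|x\|$ and $(x-\xi,v')>0$. Hence
$$\|\xi+v'\|<\|x+v'\|.\tag{5}$$

Suppose $V(x)$ occurs in $M$. Write $x=\xi^0+\xi^{1/2}+\sum\psi^j$ as a sum of weights of the factors. Then $\psi^j\in P(\mu^j)$. The sum of any $i$ odd and $i'$ even coordinates of $\xi^\zeta+v^\zeta$ is at most the sum of the first $i$ odd and first $i'$ even coordinates of $x^\zeta+v^\zeta$. So $\xi^\zeta+v^\zeta\in P(s^\zeta)$, and part 1 follows.

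Suppose also that $x+v=\pi u$. Choose a strictly decreasing vector $\beta$. For every weakly decreasing $s$, the linear form $(\pi\beta,\cdot)$ attains its maximum on $P(s)$ only at $\pi s$. Each summand of $x+v$ must attain its maximum, so $\xi^\zeta+v^\zeta=\pi s^\zeta$. This vector has the same norm as $x^\zeta+v^\zeta$, so $\xi^\zeta=x^\zeta$ by (5).

Conversely, let $\pi$ be as in part 2. Then $x=\pi u-v=x^0+x^{1/2}+\sum\pi\mu^j$ is a weight of $M$, and hence of some constituent $V(x')$. If $x'\ne x$, then (5) gives $\|x'+v\|>\|u\|$, contradicting part 1. ∎

**Proof of Theorem A.** Let $Ge$ be the dense orbit in the associated variety of $J(\lambda)$, and let $\mathbf p$ be its Jordan type.

The group $W_{[\lambda]}$ is the product of the two groups $W_m^d$ for the self-dual cosets and a symmetric group for each $\zeta\in\mathcal R$. The components of $w(\lambda)$ are the elements attached to the self-dual subsequences of $\lambda$ and to the generic subwords of its double. Let $\Xi$ be the character of $[\sigma]$ induced to $W_n$. By Proposition 2, it is the sum of the characters in Lemma 3 over
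$$x^0\in\mathcal X(s^0,D^0),\qquad x^{1/2}\in\mathcal X(s^{1/2},D^{1/2}).$$
Here $s^\zeta=s^\zeta(q^\zeta)$, the $\mu^j$ are the generic shapes, and $u=u(\lambda)$.

The module $\mathbb C[C/H]$ contains the trivial character. So (Q4), (Q5) and Frobenius reciprocity show that $[u(\mathbf p)-v]$ occurs in $\Xi$. By Lemma 3, every partial sum of $u(\mathbf p)$ is at most the corresponding partial sum of $u(\lambda)$. On the other hand, (Q1), (Q3) and (Q4) give
$$b(u(\lambda)-v)=a(w(\lambda))=\dim\mathcal B_e=b(u(\mathbf p)-v).\tag{6}$$
This forces all the partial sums to agree. Part 1 follows, since $u(\mathbf p)$ determines $\mathbf p$.

Next we describe the components of the meander. All summands in (1) are weakly decreasing.

- If $u_i=u_{i+1}$, then both $s^0$ and $s^{1/2}$ have equal terms at $i,i+1$. So every bad pair is a component.
- If $u_i-u_{i+1}=1$, then at least one of them has equal terms there. So every block lies in one component.

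In types B and D, almost all positions lie in bad pairs, so all components are finite. In type C, the vertex $0$ has degree one and all other vertices have degree two. Its component is therefore infinite and contains the cofinite block $I_0$. Thus in all types, every circle is a finite union of blocks with $p>0$.

By Lemma 3, the constituents of $\Xi$ for which $x+v$ is a rearrangement of $u$ are the $[\pi u-v]$ with $\pi s^\zeta-v^\zeta\in\mathcal X(s^\zeta,D^\zeta)$ for both $\zeta$. Given such a $\pi$, colour a position black if $\pi$ moves it to an odd place. The odd and even subsequences of $\pi s^0$ strictly decrease, so $\pi$ is the rearrangement attached to this colouring $\epsilon$.

Two colourings giving the same rearrangement of $s^\zeta$ differ only by exchanging the colours on equal pairs, and those pairs are arcs. So the condition on $\pi$ says exactly that $\epsilon$ is proper for both $D^0$ and $D^{1/2}$. Equivalently, $\epsilon$ reverses finitely many components not containing $0$.

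Reversing a bad pair does not change $u^\epsilon$, while $u^\epsilon$ determines the colours on all blocks. Hence $[u^{\epsilon_S}-v]$ occurs in $\Xi$ exactly when $S$ is a union of circles. By (Q4) and (Q5), the characters of $C$ occurring in $\mathbb C[C/H]$ are exactly the restrictions of products of the $\phi_\Gamma$. Since $C$ is abelian, $H$ is their common kernel.

Finally, consider the map $(\phi_\Gamma):C\to\{\pm1\}^h$. It is onto in type C. It is onto in type B, because the component of $0$ contains a block. In type D every block lies on a circle, so the image consists of the vectors with product $1$. ∎

**Proof of Theorem B.** By (Q1), the primitive ideals with the given central character correspond to tuples consisting of one left cell of shortest elements for each coset. In a generic coset, these cells correspond to semistandard tableaux. In a self-dual coset, Proposition 2 matches them, path by path, with the bitableaux for which $x^\zeta+v^\zeta$ is weakly decreasing. By Theorem A(1), the Jordan type is $\mathbf p$ exactly when $\sum x^\zeta=u(\mathbf p)-v$. Now apply Theorem A(2). ∎

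## 6. Proof of Theorem C

### 6.1 Comparing primitive ideals

For sequences in a self-dual coset, or for signed permutations, write $y\approx y'$ if there is a sequence $y''\in W^d_my$ such that $w(y'')$ lies in the left cell of $w(y)$, where $y''=y'$ or, if $d=1$, possibly $y''=\theta y'$.

**Lemma 4.** The ideals $J(\lambda)$ and $J(\lambda')$ are $\tilde G$-conjugate if and only if their generic subwords have the same insertion tableaux and their self-dual subsequences are related by $\approx$.

*Proof.* Consider two moves:

- exchange adjacent coordinates whose difference is not an integer;
- change the sign of the last coordinate, if its coset is generic or has $d_\zeta=1$.

Each is a non-integral simple reflection or the diagram automorphism of type D. So each preserves the ideal up to $\tilde G$-conjugacy. The moves preserve the generic subwords of the double. They change a self-dual subsequence at most by $\theta$, and they can effect this change whenever $d_\zeta=1$.

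Either side of the asserted equivalence implies that the contents agree. Using the moves, we may therefore put $\lambda$ and $\lambda'$ in the same $W_{[\lambda]}$-orbit, with the integer entries last. If the conditions on the subwords hold, we can arrange in addition that $w(\lambda)$ and $w(\lambda')$ lie in one left cell. Then the ideals are equal by (Q1).

Conversely, suppose the ideals are conjugate. If they are equal, apply (Q1). Otherwise we are in type D and $J(\lambda')=J(\theta\lambda)$. The central character is then $\theta$-invariant, so $\lambda$ contains a zero. Hence $\theta\lambda\in W_{[\lambda]}\lambda$, and (Q1) applies again. ∎

For a signed permutation $z$, let $z_y$ be obtained by replacing $\pm t$ with $\pm$ the $t$-th smallest of the numbers $|y_i|$.

**Lemma 5.** The map $z\mapsto z_y$ sends the $\approx$-class of $\hat y$ onto that of $y$. Each $z$ in the former class is the standardization of $z_y$, except that the sign of its entry $\pm1$ may differ when $d=1$ and $y$ contains a zero.

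*Proof.* The map commutes with $W_m$ and preserves antidominance. Let $z$ lie in the orbit of $\hat y$, with $w(z)$ in the left cell of $w(y)$. Shortest elements form a union of left cells, so $w(z_y)=w(z)$. Every element of that cell arises in this way. Together with the symmetry $\theta$, this proves the first assertion.

A signed permutation is determined by $w(z)$, up to the sign of $\pm1$ if $d=1$. That sign can be read from $z_y$ unless $y$ contains a zero. ∎

### 6.2 Three rows in a self-dual coset

Consider a standardized subtable with row lengths $(l,2k,l)$, shape $q$ and word $\tau$. Put $m=l+k$. Let $\eta$ be the highest word in the crystal component of $\tau$, and let $\nu=(\nu_1,\nu_2,\nu_3)$ be the shape of $\tau$. Let $n_1,k,n_3$ be the numbers of letters $1,2,3$ in $\tau$. Put $g_1=\nu_1-n_1$ and $g_2=n_3-\nu_3$.

**Lemma 6.** We have
$$q_1=\max(l+g_1,\ 2k+2\varepsilon_2),\qquad q_3=\min(l-g_2,\ 2k-2\varepsilon_1).$$

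*Proof.* Let $\bar\tau$ be $\tau$ reversed, with $1$ and $3$ exchanged. The word $\bar\tau\tau$ lists the rows of all entries, in increasing order of the entries. It has shape $q$ by the symmetry of RSK.

Let $\ell_a$ be the greatest length of a weakly increasing subword of $\tau$ in the letters $\ge a$. Then $\ell_1=\nu_1$, $\ell_2=k+\varepsilon_2$ and $\ell_3=n_3$. Splitting a weakly increasing subword of $\bar\tau\tau$ at the midpoint gives $q_1=\max(\ell_1+\ell_3,2\ell_2)$.

By Greene's theorem, $q_3$ is the least number of letters whose deletion leaves no subword $321$. A word avoids $321$ exactly when it can be cut into three consecutive pieces containing no $3$, no $2$ and no $1$ respectively. Thus $q_3$ is the minimum over all cuts of
$$\#\{3\text{'s in piece one}\}+\#\{2\text{'s in piece two}\}+\#\{1\text{'s in piece three}\}.\tag{7}$$
If the midpoint lies in the first or third piece, the minimum is $n_1+\nu_3=l-g_2$. If it lies in the second piece, the minimum is twice the number of matched pairs $21$ in $\tau$, which is $2(k-\varepsilon_1)$. ∎

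Let $F$ be the partition of the row lengths. Call the subtable *extremal* if $s^\zeta(q)=s^\zeta(F)$. This implies $|q_i-F_i|\le1$ for all $i$. Call the two words in (2) of the *first* and *second kind*, in that order.

**Lemma 7.** Suppose the subtable is extremal.

1. Its word is one of the two words (2), with $g=|\nu_2-k|$.
2. If the word is of the second kind, it has a partner.
3. If the word is of the first kind, there are $l$ disjoint chains covering the top and bottom rows and containing $\min(l,2k)$ middle entries, or possibly one fewer if $l$ is exceptional.
4. Another extremal subtable with the same row lengths is related to it by $\approx$ exactly when their highest words agree.

*Proof.* (1) Suppose $\varepsilon_1=0$. Then the insertion tableau of $\tau$ has rows $1^{n_1}3^{g_1}$, $2^k3^{g_2-g_1}$ and $3^{\nu_3}$. Hence
$$\tau=f_2^{g_2}f_1^{g_1}\eta,\qquad \varepsilon_2=g_2\ge g_1 .$$
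By the diagram symmetry of $\mathfrak{sl}_3$, the same holds with the indices $1$ and $2$ exchanged.

If $l\ge2k$, then $q_3\ge2k-1$ and $q_1\le l+1$. Lemma 6 gives $\varepsilon_1=0$ and $g_1\le1$. If $l<2k$, it gives $\varepsilon_2=0$ and $g_2\le1$. Since $k=\nu_2+g_1-g_2$, part 1 follows.

(2) The word $f_i^g\eta$ exists, because $\nu_3\le k\le\nu_1$. By Lemma 6, its subtable is tight provided that
$$2k+2g\le l\quad(\text{if }l\ge2k),\qquad 2k-2g\ge l\quad(\text{if }l<2k).\tag{8}$$
For an extremal word of the second kind, Lemma 6 gives $2k+2(g+1)\le l+1$ or $2k-2(g+1)\ge l-1$, respectively. So (8) holds and the two words are partners.

(3) If (8) holds, the subtable is tight and the chains exist. Otherwise extremality leaves two cases.

*Case $l\ge2k$ and $q_1=2k+2g=l+1$.* Then $l$ is odd. Also $k>0$, since $k=0$ would give $2g=2\nu_2\le l$. The box $(1,l+1)$ is not counted, so $d=1$. Thus $l$ is exceptional.

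Here $n_1=\nu_1\ge n_3$, so $n_3\le l/2<\ell_2$. Hence deleting the first $2$ of $\tau$ lowers $\ell_2$. After this one deletion, with $\bar\tau$ unchanged, every weakly increasing subword of $\bar\tau\tau$ has length at most $l$. So $l$ chains cover everything except one middle entry.

*Case $l<2k$ and $q_3=2k-2g=l-1$.* Then $l$ is odd. The box $(3,l)$ is not counted, so $d=0$ and $l$ is exceptional.

Add an entry $0$ to the middle row, that is, insert a letter $2$ at the midpoint of $\bar\tau\tau$. The minimum of (7) becomes $l$, so there are $l$ disjoint chains of length three. Now delete the added entry.

(4) Using $\theta$ if $d=1$, work in the orbit of $y_0=(-m,\dots,-1)$. Write $w(y)=w_1w'$, with $w'\in S_m$ and $w_1$ shortest in $w_1S_m$. Then $w'y_0$ is the subword of negative entries in the double of $y$. This subword is unaffected by $\theta$.

The left cell of $w'$ is given by the insertion tableau of this subword, or equivalently by that of the positive subword. For our subtables, the latter is the recording tableau of $\tau$. It determines $\eta$ and is determined by $\eta$.

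By (Q2), this tableau is constant on left cells. The left cells with a given tableau of shape $\nu$ have total induced character $\operatorname{Ind}_{S_m}^{W_m}\nu$. Each one with $s(y)=s^\zeta(F)$ contains $[s^\zeta(F)-v^\zeta]$, by Proposition 2. Since $F$ has at most three rows, this bipartition $(\alpha,\beta)$ has at most one row in $\beta$. Its multiplicity $c^\nu_{\alpha\beta}$ is at most one by Pieri's rule. So there is at most one such cell. ∎

### 6.3 Proof of part 1

Assume that $L(A)$ is finite dimensional. Put $x^\zeta=q^\zeta$ for generic $\zeta$, and $x^\zeta=s^\zeta(q^\zeta)-v^\zeta$ for self-dual $\zeta$.

**Step 1: generic subtables are tight, and if $r=1$ the self-dual ones are extremal.** By (Q6) and (6), $A$ maximizes $b(u(\lambda_A)-v)$ among all tables. This quantity is the sum of the $b(x^\zeta)$ over $\mathcal R\cup\{0,\frac12\}$.

We may replace $A^{\pm\zeta}$ by subtables with the same row lengths in which every entry exceeds all entries in lower rows. These are tight. So $b(x^\zeta)$ is at least the value obtained from the shape $F^\zeta$.

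The shape $q^\zeta$ dominates $F^\zeta$. For generic $\zeta$, this forces $q^\zeta=F^\zeta$. For self-dual $\zeta$ and $r=1$, we have $b(x^\zeta)=m-x^\zeta_1+x^\zeta_3$, with $q_1^\zeta\ge F_1^\zeta$ and $q_3^\zeta\le F_3^\zeta$. This forces extremality.

**Step 2: if $r=1$, the $\tilde C$-orbit of $A$ is $\{A,A^*\}$.** Let $k_\zeta$ be the middle row length of $A^\zeta$ for $\zeta\in\mathcal R$, and half that length for self-dual $\zeta$. Then
$$x_1^\zeta\ge k_\zeta\ge x_3^\zeta,\qquad\sum k_\zeta=K,\qquad\sum x^\zeta=u(\mathbf p)-v .$$

The first or the third term of $u(\mathbf p)-v$ equals $K$. Indeed, the good part $2K-\kappa$ occupies position $1$ or $3$, except in type D with $K=0$, where the third term is $0$. Hence $k_\zeta=x_1^\zeta$ for all $\zeta$, or $k_\zeta=x_3^\zeta$ for all $\zeta$, and the alternative depends only on $\mathbf p$. So conjugate tables have the same numbers $k_\zeta$.

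By (Q6) and Lemma 4, the conjugates of $A$ can now be chosen independently in each coset.

- In a generic coset, the subtable must be tight with the same insertion tableau and the same middle length. So it is $A^\zeta$ or $(A^*)^\zeta$.
- In a self-dual coset with sequence $y$, Lemma 5 writes any possible new sequence $y'$ as $z_y$ with $z\approx\hat y$. We can take $z$ to be the sequence of a three-row subtable. Indeed, a sign change of $\pm1$ in the top row keeps that row increasing, and in the middle row it is $\theta$ and can be undone. By Lemma 7(1),(4), $z$ is $\hat y$ or its partner. Conversely, both choices give $z_y\approx y$. So the possibilities are again $A^\zeta$ and $(A^*)^\zeta$.

The group $\tilde C$ is generated by $c_{l_1}$, if $l_1$ is good, and by the sign changes on the Jordan blocks of $e$ in $\mathfrak g'$. These sign changes act on $U(\mathfrak g_0,e)\cong Z(\mathfrak g_0)$ trivially or by $\theta$. So they fix tables by (Q7), and this holds for any $r$.

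The orbit therefore has at most two elements. It follows that at most one coset in $\mathcal R\cup\{0,\frac12\}$ offers two choices, and the orbit is $\{A,A^*\}$. In particular $c_{l_1}A=A^*$ when $l_1$ is good.

**Step 3: general $r$.** Apply (Q7) to $\mathfrak{gl}_{l_1+\dots+l_r}\oplus\mathfrak g'$. The upper half defines a finite dimensional module in type A. By (Q1) and the type A case of (Q6), the shapes of its coset subwords add up to the partition of the $l_i$.

Each shape dominates the partition of its own row lengths, and the sum of these partitions dominates that of the $l_i$. So the upper half is tight in every coset, and its rearrangements are defined.

A rearrangement has the same type A primitive ideal. Centralizers in $\mathrm{GL}$ are connected, so it labels the same module for the new order of the rows [BG2, Theorem 3.1]. By (Q7), the same is true for $U(\mathfrak g,e)$.

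We may thus assume $i=r$. Apply (Q7) to the Levi subalgebra whose classical factor corresponds to the three middle rows. Then Step 2 gives the stated action. If that factor is $\mathfrak{so}_2$, the generator is simply $\theta$. It preserves the chosen parabolic subalgebra and changes the sign of the one entry, as $*$ does. ∎

### 6.4 Proof of part 2

**Strict tables give finite dimensional modules.** We claim that (S2) implies $s^\zeta(q)=s^\zeta(F)$, where $q=q^\zeta$ and $F=F^\zeta$. If the convention on zeros applies, first standardize and change the sign of $\pm1$. This does not change $s^\zeta(q)$, by (Q3).

Write $q',F'$ for the transposed partitions. Greene's theorem gives $\delta_j=\sum_{i\le j}(F_i'-q_i')$. Hence
$$2\delta_j-\delta_{j-1}-\delta_{j+1}\le F'_j-F'_{j+1}=\#\{\text{rows of length }j\}.$$

Suppose $\delta$ is not identically zero. Let $[j_1,j_2]$ be a maximal interval on which it takes its largest value. The inequality shows that $j_1$ and $j_2$ are row lengths. If $j_1=j_2$, at least two rows have that length. So at least one endpoint is an outer row length. By (S2), the largest value is $1$, each endpoint is exceptional or equal to $2k$, and they are not both $2k$.

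For each such interval, $q$ differs from $F$ by losing the box $(F'_{j_1},j_1)$ and gaining the box $(F'_{j_2+1}+1,j_2+1)$. There are no other differences. Note that $F'_j$ is odd for $j\le2k$ and even for $j>2k$.

- If $d=0$, then $j_1$ is odd and less than $2k$, while $j_2$ is odd and less than $2k$ or equals $2k$. Both boxes have even coordinate sum.
- If $d=1$, then $j_2$ is odd and greater than $2k$, while $j_1$ is odd and greater than $2k$ or equals $2k$. Both boxes have odd coordinate sum.

In either case neither box is counted, which proves the claim.

Consequently, under (S1) and (S2), condition (S3) is equivalent to $u(\lambda_A)=u(\mathbf p)$. By Theorem A(1) and (Q6), this is equivalent to finite dimensionality of $L(A)$. So strict tables and their conjugates give finite dimensional modules.

**Every orbit contains a strict table.** Let $L(A)$ be finite dimensional. By Step 1 and the preceding paragraph, it suffices to find a conjugate table satisfying (S2).

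First suppose that each self-dual subtable has distinct entries. In particular it contains no zero. Choose a conjugate $B$ whose upper half has as many positive entries in self-dual cosets as possible.

Fix a self-dual coset $\zeta$ and a row of the upper half, with $j$ entries in $\zeta$. Rearrange so that this row comes last in the upper half. This preserves the entries and the insertion tableaux of both halves, and hence all the $\delta_j$.

By (Q7) and Step 1, the three middle rows are extremal in $\zeta$. Their word is of the first kind. Otherwise Lemma 7(2), Step 2 and (Q7) would give a conjugate table with one more letter $1$, and so with one more positive entry in the upper half.

Take the $j$ chains supplied by Lemma 7(3). The upper half is tight in $\zeta$, so it has $j$ disjoint chains containing $\min(j,\text{length})$ entries of every row. Its last row has exactly $j$ entries, so each of these chains ends there. Join them, and their mirror images, to the chains through the three middle rows. This gives $\delta_j=0$, or $\delta_j\le1$ if $j$ is exceptional. Thus $B$ satisfies (S2).

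In general, replace the self-dual subtables of $A$ by their standardizations, subtracting $\frac12$ from the absolute values in the half-integer coset. This preserves $u(\lambda_A)$, and hence finite dimensionality. Find a conjugate satisfying (S2) as above, and restore the original absolute values.

By Lemmas 4 and 5 and (Q6), the resulting table is conjugate to $A$. By the second assertion of Lemma 5, its chains remain chains, given the convention on the two central zeros. So it satisfies (S2). ∎
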